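\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\EE{\mathbb{E}}
\newcommand\Aff{\mathbb{A}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
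\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{The integral Hasse principle in families of affine conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For 100\% of the pairs of integer polynomials $f,g$ of given degrees that satisfy a local condition, we show that $f(t)x^2-g(t)y^2=1$ has a solution in integers precisely when $fg$ is positive at infinitely many integers. Almost all of these surfaces are simply connected and have no Brauer--Manin obstruction. When both degrees are odd, exactly half of them have an integral point.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the proportion of members of a family of varieties that actually satisfy the Hasse principle. We work with integral points, and first recall the terminology; see~\cite{CTX} for details. Let $\sX$ be an affine scheme of finite type over $\ZZ$, with smooth generic fibre $X$. An \emph{adelic point} of $\sX$ is an element of $X(\RR)\times\prod_p\sX(\ZZ_p)$. The \emph{integral Hasse principle} fails for $\sX$ if there is an adelic point but $\sX(\ZZ)$ is empty. An adelic point $(P_v)$ that comes from $\sX(\ZZ)$ satisfies
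\[
\sum_v \inv_v \alpha(P_v)=0 \qquad\text{for all }\alpha\in\Br X .
\]
If adelic points exist but none has this property, there is a \emph{Brauer--Manin obstruction}. For rational points on proper varieties the definitions are analogous.

Bright~\cite{Bright}, building on work with Browning and Loughran~\cite{BBL}, gave conditions under which 100\% of the proper varieties in a family have no Brauer--Manin obstruction to the Hasse principle. The obstruction stands in there for the question of real interest, which is whether points exist. That question has since been answered for several families of rationally connected varieties. The Hasse principle holds for 100\% of Fano hypersurfaces, by Browning, Le Boudec and Sawin~\cite{BLS} and, for cubic surfaces, Browning and Zanoli~\cite{BZ}. It holds for 100\% of the conic bundles studied by Frei and Sofos~\cite{FS}. For integral points, Ghosh and Sarnak~\cite{GS} proved it for 100\% of Markoff surfaces. Each of these results either counts solutions of polynomial size, or uses a fibration whose fibres satisfy the Hasse principle.

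We treat a family to which neither approach applies. Fix integers $d_1,d_2\ge1$, and let $\sP$ be the set of pairs $(f,g)$ in $\ZZ[t]$ with $\deg f\le d_1$ and $\deg g\le d_2$. To each pair we attach the surface
\[
\sX_{f,g}\colon\quad f(t)x^2-g(t)y^2=1
\]
in $\Aff^3_\ZZ$. For $d_1=d_2=1$ these are affine cubic surfaces, and are log K3 surfaces of the kind studied by Harpaz~\cite{Harpaz1,Harpaz2}. The fibre above an integer $t$ is an equation of Pell type. Such equations can fail the integral Hasse principle, and their smallest solutions are expected to be exponentially large as a rule.

The following classical example shows how solubility can nevertheless be proved.

\begin{theorem*}[Legendre]
If $p$ and $q$ are primes congruent to $3$ modulo $4$ with $\leg pq=1$, then $px^2-qy^2=1$ has a solution in integers.
\end{theorem*}

The fundamental unit of $\QQ(\sqrt{pq})$ solves one equation from a short list, and congruences rule out all the others. We will show that almost every suitable surface has fibres on which an argument of this kind succeeds.

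\begin{definition}
A pair $(f,g)$ is \emph{admissible} if, for every prime $p$, there is a point $(t,x,y)\in\sX_{f,g}(\ZZ_p)$ with $p^2\nmid f(t)g(t)$. It is \emph{indefinite} if $f(t)g(t)>0$ for infinitely many integers $t$.
\end{definition}

To count pairs, we define the height $H(f,g)$ to be the largest absolute value of a coefficient of $f$ or $g$. The admissible pairs have positive density in $\sP$, by Lemma~\ref{lem:density} below.

\begin{theorem}\label{thm}
Let $d_1,d_2\ge 1$ and $A>0$ be fixed.
\begin{enumerate}
\item For 100\% of the admissible indefinite pairs, $\sX_{f,g}(\ZZ)$ is non-empty. In fact there are at least $(\log H(f,g))^A$ integers $t$ above which the fibre has infinitely many integral points.
\item For 100\% of the pairs that are not indefinite, $\sX_{f,g}(\ZZ)$ is empty.
\end{enumerate}
\end{theorem}

Here and below, a statement holds for 100\% of the pairs of a given kind if the set $\mathcal E$ of exceptions satisfies
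\[
\lim_{B\to\infty}\frac{\#\{(f,g)\in\mathcal E\mid H(f,g)\le B\}}{\#\{(f,g)\in\sP\mid H(f,g)\le B\}}=0 .
\]

Theorem~\ref{thm} is unconditional. Its closest predecessor is Harpaz's article~\cite{Harpaz2}, which carried Swinnerton-Dyer's descent-fibration method~\cite{CTSSD} over from genus one curves to affine conics. That method requires polynomials to take prime values simultaneously, and for a given irreducible polynomial in one variable of degree at least $2$ this is out of reach. We obtain the prime values on average, following Skorobogatov and Sofos~\cite{SS}. For recent applications of Swinnerton-Dyer's method to rational points, see~\cite{CTS26}.

Our second result is the analogue of Bright's theorem for this family.

\begin{theorem}\label{thm2}
For 100\% of pairs, there is no Brauer--Manin obstruction to the integral Hasse principle on $\sX_{f,g}$.
\end{theorem}

Together, the two theorems measure exactly how well the obstruction predicts the existence of points.

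\begin{corollary}\label{cor}
If $d_1+d_2$ is odd, then $\sX_{f,g}$ has an integral point for 100\% of admissible pairs. If $d_1$ and $d_2$ are both odd, then the pairs giving an integral point have relative density $1/2$ among the admissible pairs. So do the pairs for which the integral Hasse principle fails with no Brauer--Manin obstruction.
\end{corollary}

Individual failures caused by the shape of the real points near infinity were found by Harpaz~\cite{Harpaz1} and by Jahnel and Schindler~\cite{JS}. Theorem~\ref{thm} says that, for admissible pairs, this is almost always the only cause of failure.

\begin{remark}
\'Etale covers do not explain the failures either: if $fg$ is separable and $f$ is non-constant, then $X(\CC)$ is simply connected. The projection to the $t$-line is smooth and surjective with connected general fibre, so the fundamental group is generated by loops in such a fibre~\cite[Lemma~1.5]{Nori}. Above a disc about a root of $f$, the surface is isomorphic to the part of $tx^2=1+y^2$ lying above a disc about $0$. By rescaling $t$ and $x$, that part is homotopy equivalent to the whole of $tx^2=1+y^2$. This last surface is simply connected, because the substitution $y=i+x^2z$, $t=z(2i+x^2z)$ embeds $\CC^2$ in it as a dense Zariski open subset.
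\end{remark}

\begin{remark}
Our results have two limitations. First, they concern integral points; we prove nothing about rational points on proper varieties. Second, admissibility is stronger than solubility in every $\ZZ_p$, and the pairs left out have positive density. If $p^2$ is forced to divide $f(t)g(t)$, then solubility of a fibre can depend on $2^k$-th power residue symbols of a fundamental unit modulo $p$. The descent used here does not control these.
\end{remark}

Throughout, $(\cdot,\cdot)_v$ is the Hilbert symbol, with values $\pm1$. For $w\ge2$ we write $M_w=\prod_{v\le w}v^4$, the product being over primes.

\section{Outline of the proof}

Let $a,b$ be positive integers with $D=ab$ squarefree. The fundamental unit of $\QQ(\sqrt D)$ provides a squarefree divisor $d>1$ of the discriminant that is the norm of an algebraic integer. If local conditions leave $d=a$ as the only possibility, then $ax^2-by^2=1$ is soluble. We look for integers $t$ with
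\[
f(t)=a_0p,\qquad g(t)=b_0q,
\]
where $p,q$ are large primes and $a_0,b_0$ are composed of primes from a fixed finite set $S$.

In Section~\ref{sec:descent} we show that two conditions then suffice for the fibre to have an integral point. One is that $f(t)$ be a square modulo $q$. The other is that a certain square matrix over $\FF_2$, of R\'edei type, be invertible. Quadratic reciprocity eliminates $p$ and $q$ from this matrix, so that it depends only on congruence conditions at $S$.

The congruence conditions supplied by admissibility need not make the matrix invertible. In Section~\ref{sec:local} we add primes to $S$ one at a time, lowering the corank at each step. Almost every pair has enough primes of the kind required. In Section~\ref{sec:primes}, a second moment computation produces the integers $t$, with the right Legendre symbol, for most pairs in a given residue class. Section~\ref{sec:proof} combines these results to prove Theorem~\ref{thm}.

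In Section~\ref{sec:brauer} we prove Theorem~\ref{thm2}. For a general pair, the $2$-primary part of the Brauer group is generated modulo constants by one class. This class takes both of its values at a suitable prime dividing the resultant; it is \emph{prolific} there, in the language of~\cite{Bright}. Classes of odd order are dealt with by an involution.

\section{Descent on the fibres}\label{sec:descent}

\begin{definition}
Let $S$ be a finite set of primes containing $2$. A \emph{local datum} on $S$ is a collection $(a_v,b_v)\in\ZZ_v^2$, for $v\in S$, such that $\ord_v(a_vb_v)\le1$ and $a_vx^2-b_vy^2=1$ is soluble in $\ZZ_v$.
\end{definition}

Given a local datum, let $R$ be the set of $v\in S$ for which $\QQ_v(\sqrt{a_vb_v})/\QQ_v$ is ramified. Let $G\subset\QQ^\times/\QQ^{\times2}$ be generated by $-1$ and the primes in $R$. Define characters of $\QQ^\times$ by
\[
\rho_v(d)=(d,a_vb_v)_v\quad(v\in R),\qquad \sigma(d)=\sgn(d)\prod_{v\in S}(d,-b_v)_v .
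\]
Together they give a linear map
\begin{equation}\label{eq:redei}
\big((\rho_v)_{v\in R},\sigma\big)\colon G\longrightarrow\{\pm1\}^R\times\{\pm1\}
\end{equation}
between $\FF_2$-vector spaces of dimension $\#R+1$. The \emph{corank} of the datum is the dimension of the kernel, and the datum is \emph{regular} if its corank is zero. Changing $a_v$ and $b_v$ modulo $v^4$ multiplies them by squares of units, and so affects none of these notions.

\begin{proposition}\label{prop:descent}
Fix a regular local datum on $S$. Let $a=a_0p$ and $b=b_0q$, where $a_0,b_0$ are positive integers with all prime factors in $S$, and $p,q$ are distinct primes outside $S$. Suppose that $(a,b)\equiv(a_v,b_v)\pmod{v^4}$ for all $v\in S$, and that $\leg aq=1$. Then $ax^2-by^2=1$ has infinitely many solutions in integers.
\end{proposition}

\begin{proof}
The integer $D=ab$ is squarefree. Let $\fo$ be the ring of integers of $k=\QQ(\sqrt D)$; the primes ramified in $k$ are $p$, $q$ and those in $R$.

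We begin with the argument of Legendre and Dirichlet. Let $\varepsilon$ generate the group of totally positive units of $\fo$. Since $1+\varepsilon=\varepsilon(1+\bar\varepsilon)$, the ideal $(1+\varepsilon)$ is Galois-invariant. It is therefore a positive integer $r$ times a product of distinct ramified prime ideals. So $\beta=(1+\varepsilon)/r$ is a totally positive element of $\fo$, whose norm $d$ is a product of distinct ramified primes. If $d$ were $1$, then $\beta$ would be a totally positive unit with $\beta^2=\beta/\bar\beta=\varepsilon$. Hence $d>1$.

We claim that $d=a$. The symbol $(a,D)_v=(a,-b)_v$ is trivial for $v\in S$, by local solubility. It is trivial at $q$ by hypothesis, at the real place because $a>0$, and at the odd primes not dividing $D$. By the product formula it is also trivial at $p$. Thus $a$ is a norm from $k$; since $-D$ is a norm, so is $-b$.

Multiply $d$ by $a$ if $p\mid d$, and by $-b$ if $q\mid d$. Modulo squares, the result is an element $d'\in G$ that is a norm from $k$. In particular $\rho_v(d')=1$ for $v\in R$, and
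\[
(d',-b)_q=\leg{d'}q=(d',D)_q=1 .
\]
The symbol $(d',-b)_v$ equals $\sgn(d')$ at the real place and is trivial at all primes outside $S\cup\{q\}$. So the product formula gives $\sigma(d')=1$. By regularity $d'$ is a square, and $d$ lies in the group generated by $a$ and $-b$ modulo squares. As $d>1$ is squarefree, this forces $d=a$.

Suppose that $\beta\notin\ZZ[\sqrt D]$. Then $D\equiv1\pmod4$, and $4a=m^2-Dn^2$ with $a,m,n$ odd, so $D\equiv5\pmod 8$ and $\fo/2\fo\cong\FF_4$. Because $(\beta)^2=(a)$, the element $\beta^3/a$ lies in $\fo$. It has norm $a$ and is congruent to $1$ modulo $2\fo$, so it lies in $\ZZ[\sqrt D]$.

In every case, then, there are integers $z,y$ with $z^2-aby^2=a$. Since $a$ is squarefree we have $z=ax$, giving $ax^2-by^2=1$. Multiplying $z+y\sqrt D$ by units of norm $1$ in $\ZZ[\sqrt D]$ gives infinitely many solutions.
\end{proof}

\section{Choice of local conditions}\label{sec:local}

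\begin{lemma}\label{lem:step}
Suppose that a local datum on $S$ is not regular. Then there is a reduced residue class modulo $m=8\prod_{v\in S}v$ with the following property. Let $\ell$ be a prime in this class, and let $a_\ell,b_\ell\in\ZZ_\ell$ satisfy $\ord_\ell(a_\ell)=1$ and $-b_\ell\in\ZZ_\ell^{\times2}$. Then adjoining $(a_\ell,b_\ell)$ gives a local datum on $S\cup\{\ell\}$ whose corank is smaller by one.
\end{lemma}

\begin{proof}
The map~\eqref{eq:redei} is neither injective nor surjective. Choose $d\ne1$ in its kernel. Choose also a character
\[
r=\sigma^e\prod_{v\in R'}\rho_v,\qquad e\in\{0,1\},\quad R'\subset R,\quad (e,R')\ne(0,\emptyset),
\]
that is trivial on $G$. On primes $\ell\notin S$, both $\leg d\ell$ and $r(\ell)$ are given by Dirichlet characters modulo $m$. The first is non-trivial.

To see that the second is non-trivial, write $r=\sgn^e\prod_{v\in S}r_v$, where $r_v$ is a character of $\QQ_v^\times$. If the Dirichlet character were trivial, each $r_v$ would be trivial on $\ZZ_v^\times$. Then $r(-1)=1$ would give $e=0$, and so $r_v=\rho_v$ for $v$ in the non-empty set $R'$. This is impossible, because $\rho_v$ is ramified.

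A group is not the union of two proper subgroups, so there is a class on which both characters equal $-1$. Take $\ell$ in this class. The enlarged collection is a local datum, since $-b_\ell$ is the square of a unit. The character $\sigma$ is unchanged, $G$ acquires the generator $\ell$, and there is one new character $\rho_\ell$.

Since $r(\ell)=-1$, the image of $\ell$ under the old characters lies outside the image of $G$. So the old characters have the same kernel on the enlarged group as on $G$. That kernel contains $d$, and $\rho_\ell(d)=\leg d\ell=-1$. Hence the corank drops by one.
\end{proof}

Let $\hat\sP=\sP\otimes\hat\ZZ$, with Haar probability measure $\mu$. Admissibility makes sense for elements of $\hat\sP$. Write $\Sigma$ for the set of admissible elements, and $\Sigma_w$ for the set of those satisfying the condition at the primes $p\le w$. The set $\Sigma_w$ is a union of residue classes modulo $M_w$.

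We will use the following observation. If $p>d_1+d_2$ and neither $f$ nor $g$ is zero modulo $p$, then $f(t)g(t)$ is a unit for some $t\in\ZZ_p$. The fibre above any such $t$ is smooth with at least $p-1$ points modulo $p$, so it has a $\ZZ_p$-point.

\begin{lemma}\label{lem:density}
We have $\mu(\Sigma)>0$. Among the pairs whose coefficients have prescribed signs, the admissible pairs have density $\mu(\Sigma)$.
\end{lemma}

\begin{proof}
The condition at each prime is open and holds for $f=g=1$. By the observation above, it fails with probability $O(p^{-2})$. Hence $\mu(\Sigma)>0$. The pairs in $\Sigma_w$ have density $\mu(\Sigma_w)$, which tends to $\mu(\Sigma)$. For large $w$, a pair in $\Sigma_w\setminus\Sigma$ has $f$ or $g$ divisible by a prime $p>w$, and such pairs have upper density $O(\sum_{p>w}p^{-2})$.
\end{proof}

Let $\Omega_w\subset\Sigma_w$ be the set of $(f,g)$ for which there is an integer $t_0$ such that $(f(t_0),g(t_0))$ defines a regular local datum on the primes $v\le w$. It too is a union of residue classes modulo $M_w$, and one $t_0$ serves for a whole class.

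\begin{proposition}\label{prop:local}
The measure $\mu(\Sigma_w\setminus\Omega_w)$ tends to $0$ as $w\to\infty$.
\end{proposition}

\begin{proof}
Call an odd prime $\ell$ \emph{useful} for $(f,g)$ if $\ord_\ell f(0)=1$ and $-g(0)\in\ZZ_\ell^{\times2}$. These events are independent, with probabilities $(\ell-1)^2/2\ell^3$. By Dirichlet's theorem and the Borel--Cantelli lemmas, almost every element of $\hat\sP$ has the following two properties. Every reduced residue class, to every modulus, contains infinitely many useful primes; and $f$ and $g$ vanish modulo only finitely many primes.

Let $(f,g)\in\Sigma$ have these properties. Let $S$ consist of the primes up to $d_1+d_2$ and those modulo which $f$ or $g$ vanishes. Admissibility gives $t_v\in\ZZ_v$, for $v\in S$, such that $(f(t_v),g(t_v))$ is a local datum. Apply Lemma~\ref{lem:step} repeatedly, each time with a useful prime $\ell$ and $t_\ell=0$. After finitely many steps we have a regular datum on a larger set $S'$.

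Now let $w\ge\max S'$. For the remaining primes $v\le w$, choose $t_v$ with $f(t_v)g(t_v)$ a unit. These primes are odd, so adjoining them changes neither $R$, nor $G$, nor the map~\eqref{eq:redei}. The Chinese Remainder Theorem shows that $(f,g)\in\Omega_w$.

Thus almost every element of $\Sigma$ lies in $\Omega_w$ for all large $w$, and so $\mu(\Sigma\setminus\Omega_w)\to0$. Since also $\mu(\Sigma_w\setminus\Sigma)\to0$, the result follows.
\end{proof}

\section{Prime values}\label{sec:primes}

The method of this section, including the use of the quadratic large sieve, follows~\cite{SS}. We give a direct proof of the statement that we need.

Fix $w\ge2$, $A>0$ and $0<\delta<1/2$, and put $M=M_w$. Fix an integer $t_0$ and a residue class $\cC\subset\sP$ modulo $M$ such that $\ord_v(f(t_0)g(t_0))\le1$ for all $v\le w$ and $(f,g)\in\cC$. Let $a_0$ and $b_0$ be the products of the primes $v\le w$ dividing $f(t_0)$ and $g(t_0)$ respectively.

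Call an integer $t\equiv t_0\pmod M$ \emph{good} for $(f,g)$ if
\[
f(t)=a_0p,\qquad g(t)=b_0q,\qquad \leg{f(t)}q=1
\]
for distinct primes $p,q>w$. Let $\cC(B)$ be the set of pairs in $\cC$ of height at most $B$ in which the coefficients of $t^{d_1}$ in $f$ and of $t^{d_2}$ in $g$ are both at least $\delta B$.

\begin{proposition}\label{prop:primes}
The proportion of pairs in $\cC(B)$ having fewer than $(\log B)^A$ good integers is at most $c/w+o(1)$ as $B\to\infty$, where $c$ is an absolute constant.
\end{proposition}

Put $T=(\log B)^{A+3}$, and let $I$ be the set of integers $t\in[T,2T]$ with $t\equiv t_0\pmod M$. For large $B$, all values $f(t)$ and $g(t)$ with $t\in I$ and $(f,g)\in\cC(B)$ lie between $B$ and some $Z=B(\log B)^{O(1)}$. Write $\EE$ for the average over $\cC(B)$. Under it the coefficients are independent, and each is uniformly distributed on a residue class modulo $M$ in an interval of length at least $B/2$. Implied constants may depend on all the fixed data unless we say otherwise.

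We use two standard estimates. The first is the Siegel--Walfisz theorem: for fixed $C$, if $J$ is the intersection of a subinterval of $[1,Z]$ with a reduced residue class modulo $k\le(\log B)^C$, then
\begin{equation}\label{eq:SW}
\sum_{p\in J}\log p=\frac{k}{\varphi(k)}\,\#J+O\big(B(\log B)^{-C}\big).
\end{equation}
The second is due to Heath-Brown~\cite[Corollary~4]{HB}: if $|\alpha_m|,|\beta_n|\le1$, then
\begin{equation}\label{eq:HB}
\sum_{m\le Z}\ \sum_{n\le Z,\ n\text{ odd}}\alpha_m\beta_n\leg mn\ll_\epsilon Z^{3/2+\epsilon}.
\end{equation}

Set $u_1(m)=\frac{\varphi(M)}M\log p$ if $m=a_0p$ with $p>w$ prime, and $u_1(m)=0$ otherwise. Define $u_2$ in the same way using $b_0$. For $t\in I$ put
\[
U_t=u_1(f(t))\,u_2(g(t)),\qquad \psi_t=\leg{f(t)}{g(t)/b_0},\qquad W_t=U_t(1+\psi_t).
\]
The Jacobi symbol makes sense because $g(t)/b_0$ is odd and positive. For $h\neq0$, let $\kappa(h)=\prod_{p\mid h,\ p>w}p/(p-1)$.

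\begin{lemma}\label{lem:moments}
Uniformly for distinct $t,t'\in I$, we have
\[
\EE\,W_t=1+o(1),\qquad \EE\,W_tW_{t'}=(1+o(1))\,\kappa(t'-t)^2 .
\]
\end{lemma}

\begin{proof}
Fix the coefficients of $f$ and $g$ in degrees $2$ and above; our estimates will be uniform in them. The remaining coefficients $(c_0,c_1)$ of $f$ take $Q\asymp B^2$ values. Applying~\eqref{eq:SW} to the sum over $c_0$, with modulus $M/a_0$, gives
\begin{equation}\label{eq:first}
\sum_{c_0,c_1}u_1(f(t))=(1+o(1))\,Q .
\end{equation}

Put $h=t'-t$, which is a multiple of $M$. Let $n_m$ be the number of $(c_0,c_1)$ with $f(t)=m$; there are $O(BT)$ values of $m$ that occur. For a given $m$, the coefficient $c_1$ runs over a residue class modulo $M$ in an interval, and determines $c_0$. We have $f(t')=m+h(c_1+e)$ for a fixed integer $e$. So $f(t')$ runs over $n_m$ consecutive terms of a progression of difference $M|h|$, all congruent to $m$ modulo $h$.

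If $u_1(m)\ne0$, then $m/a_0$ is a prime larger than $|h|$. The values $f(t')/a_0$ therefore lie in a reduced class modulo $M|h|/a_0$. By~\eqref{eq:SW}, the sum of $u_1(f(t'))$ over them is $\kappa(h)n_m+O(B(\log B)^{-C})$. We multiply by $u_1(m)$, sum over $m$, take $C$ large and use~\eqref{eq:first}, to obtain
\[
\sum_{c_0,c_1}u_1(f(t))\,u_1(f(t'))=(1+o(1))\,\kappa(h)\,Q .
\]
The same estimates hold for $g$, which is independent of $f$. Hence
\begin{equation}\label{eq:U}
\EE\,U_t=1+o(1),\qquad \EE\,U_tU_{t'}=(1+o(1))\,\kappa(h)^2 .
\end{equation}

Next let $\Phi$ be any function of $(f(t'),g(t'))$ that is $O((\log B)^2)$. We claim that
\begin{equation}\label{eq:osc}
\EE\,U_t\psi_t\Phi=o(1).
\end{equation}
There are $O(B^2T^2)$ possibilities for $(f(t'),g(t'))$. Once this pair is fixed, $f$ is determined by $f(t)$ and $g$ by $g(t)$, and these two values range independently over subsets of $[1,Z]$. The sum of $U_t\psi_t$ over them is $O(Z^{3/2+\epsilon}(\log B)^2)$, by~\eqref{eq:HB}. The full sum, which has $\asymp B^4$ terms, is thus $O(B^{7/2+2\epsilon})$. This proves~\eqref{eq:osc}.

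The lemma follows from~\eqref{eq:U} and~\eqref{eq:osc}, because $W_t=U_t+U_t\psi_t$ and
\[
W_tW_{t'}=U_tU_{t'}+U_t\psi_tW_{t'}+U_{t'}\psi_{t'}U_t .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:primes}]
Let $n=\#I\asymp T$ and $N=\sum_{t\in I}W_t$. Write $\kappa(h)^2=\sum_{k\mid h}\gamma(k)$. Here $\gamma$ is non-negative, multiplicative and supported on squarefree integers with no prime factor up to $w$, and $\gamma(p)\le4/p$. For such $k$, at most $2n^2/k$ pairs $t\ne t'$ in $I$ have $k\mid t'-t$. Therefore
\[
\sum_{t\ne t'}\kappa(t'-t)^2\le n^2\Big(1+2\sum_{k>1}\frac{\gamma(k)}k\Big)\le n^2\Big(1+\frac{c'}w\Big)
\]
with $c'$ absolute. Since $0\le W_t\ll(\log B)^2$, the diagonal terms satisfy
\[
\sum_{t\in I}\EE\,W_t^2\ll n(\log B)^2=o(n^2).
\]
Lemma~\ref{lem:moments} now gives $\EE(N-n)^2\le(c'/w+o(1))n^2$.

By Chebyshev's inequality, $N\ge n/2$ outside a proportion $4c'/w+o(1)$ of $\cC(B)$. When $N\ge n/2$, there are $\gg(\log B)^{A+1}$ integers $t\in I$ with $W_t>0$. Each of them is good unless $b_0f(t)=a_0g(t)$. This equality holds for some $t\in I$ only for a proportion $O(T/B)$ of the pairs.
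\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{sec:proof}

Consider the pairs of height at most $B$, and fix $0<\delta<1/2$. After discarding a proportion $O(\delta)$ of them, we may assume that the coefficients of $t^{d_1}$ in $f$ and $t^{d_2}$ in $g$ have absolute value at least $\delta B$.

We first prove~(1). The substitutions $t\mapsto-t$ and $(f,g,x,y)\mapsto(-g,-f,y,x)$ preserve the equation, the height and admissibility; the second exchanges $d_1$ and $d_2$. They transform any indefinite pair into one with both leading coefficients positive. So it is enough to treat such pairs, for all $d_1,d_2$.

Fix $w$. The admissible pairs outside $\Omega_w$ have upper density at most $\mu(\Sigma_w\setminus\Omega_w)$. For each residue class $\cC$ modulo $M_w$ contained in $\Omega_w$, choose $t_0$ giving a regular local datum. By Proposition~\ref{prop:descent}, the fibre above every good integer has infinitely many integral points. Applying Proposition~\ref{prop:primes} to each of these finitely many classes, we find that the exceptions to~(1) have upper density
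\[
O\big(\delta+\mu(\Sigma_w\setminus\Omega_w)+1/w\big),
\]
with an absolute implied constant. Let $\delta\to0$ and $w\to\infty$, and apply Proposition~\ref{prop:local}.

Now we prove~(2). There is a constant $C$, depending only on $\delta$ and the degrees, such that $|f(t)|>1$ and $|g(t)|>1$ for all real $t$ with $|t|>C$. If the pair is not indefinite, then $f(t)g(t)<0$ for all such $t$. The form $f(t)x^2-g(t)y^2$ is then definite, and does not represent $1$ over $\ZZ$.

It remains to show that, for each fixed integer $t$, the fibre above $t$ has an integral point only for a set of pairs of density zero. It has no point if some odd prime $\ell$ divides $f(t)$ while $-g(t)$ is a quadratic non-residue modulo $\ell$. The pairs avoiding this for all odd $\ell\le w$ have density
\[
\prod_{2<\ell\le w}\Big(1-\frac{\ell-1}{2\ell^2}\Big),
\]
which tends to $0$ as $w\to\infty$. This completes the proof of Theorem~\ref{thm}.

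\section{The Brauer group}\label{sec:brauer}

We now prove Theorem~\ref{thm2}, using the standard properties of residues found in~\cite{CTSbook}. Write $X$ for the generic fibre of $\sX_{f,g}$ over $\ZZ$, and put
\[
E_f=\QQ[t,z]/(f,\,z^2+g),\qquad E_g=\QQ[t,z]/(g,\,z^2-f).
\]

\begin{lemma}\label{lem:generic}
The following conditions hold for 100\% of pairs.
\begin{enumerate}
\item The degrees of $f$ and $g$ are $d_1$ and $d_2$, and $E_f\otimes E_g\otimes\QQ(i)$ is a field.
\item There is a prime $p>2(d_1+d_2)+1$ such that $f$ modulo $p$ is separable of degree $d_1$, and $g$ modulo $p$ is non-zero and has exactly one root in common with it. Moreover, the root $\theta_1\in\ZZ_p$ of $f$ lifting the common root satisfies $\ord_pg(\theta_1)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the variety of $(f,g,\theta,\theta',z,z')$ satisfying
\[
\theta\ne\theta',\qquad f(\theta)=g(\theta')=0,\qquad g(\theta)=-z^2,\qquad f(\theta')=z'^2 .
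\]
It is an affine space bundle over an open subset of $\Aff^4$, and so is geometrically integral. Its fibre above a general pair $(f,g)$ is $\Spec(E_f\otimes E_g)$. Hence~(1) holds outside a thin set, and thin sets have density zero~\cite[Sections~9.2 and~13.1]{Serre}.

The condition in~(2) at a given $p$ is a congruence modulo $p^2$. It has probability $(1+o(1))/p$, as one sees by choosing the common root and the two cofactors. These conditions are independent and $\sum1/p$ diverges, which proves~(2).
\end{proof}

From now on assume these conditions, so that $f$ and $g$ are irreducible and coprime. The projection $\pi\colon X\to\Aff^1$ to the $t$-line is smooth. Its fibres at $f=0$ and $g=0$ are affine lines over $E_f$ and $E_g$, and its other fibres are geometrically integral.

Let $K=\QQ(t)$ and $L=K(\omega)$, where $\omega^2=fg$. The generic fibre of $\pi$ is a projective conic with one closed point, of residue field $L$, removed. For $\alpha\in\Br X$ let $\partial\alpha\in\mathrm H^1(L,\QQ/\ZZ)$ be the residue at that point. The reciprocity law on the conic gives $\cores_{L/K}\partial\alpha=0$.

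Let $\theta$ be a root of $f$, and define
\[
\cA=\cores_{\QQ(\theta)/\QQ}\big(t-\theta,\,-g(\theta)\big)\in\Br K .
\]
Its only residue on $\Aff^1$ is $-g(\theta)$, at $f=0$. This becomes trivial in $E_f$, so $\cA$ defines an element of $\Br X$, killed by $2$.

\begin{lemma}\label{lem:vertical}
If $\partial\alpha=0$, then $\alpha\in\Br\QQ+\{0,\cA\}$.
\end{lemma}

\begin{proof}
The class extends to the projective conic, and so comes from some $\gamma\in\Br K$. By the description of the fibres, $\gamma$ can be ramified on $\Aff^1$ only at $f=0$, with residue $-g(\theta)$, and at $g=0$, with residue the class of $f$. The algebra $(f,-g)$ has both of these residues and is split on $X$. After subtracting multiples of $(f,-g)$ and $\cA$, we are left with an element of $\Br\Aff^1=\Br\QQ$.
\end{proof}

The elements $r+s\omega$ of norm $1$ act on the fibres of $\pi$ by
\[
(r+s\omega)\cdot(x,y)=(rx+sgy,\ ry+sfx).
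\]
This is multiplication of $x\sqrt f+y\sqrt g$ by $r+s\sqrt{fg}$. For $P=(x,y)$, put $\iota P=(x,-y)$ and $\varepsilon(P)=fx^2+gy^2+2xy\omega$. Then $\varepsilon(P)$ has norm $1$, and
\begin{equation}\label{eq:eps}
\varepsilon(\tau P)=\tau^2\varepsilon(P),\qquad \iota P=\varepsilon(P)^{-1}P .
\end{equation}

\begin{lemma}\label{lem:translate}
Let $F$ be a field containing $\QQ$, and let $P\in X(F)$ lie above a point $t$ with $f(t)g(t)\ne0$. Put $L_t=F[\omega]/(\omega^2-f(t)g(t))$. Let $\alpha\in\Br X$, and let $\chi\in\mathrm H^1(L_t,\QQ/\ZZ)$ be the residue at infinity of its restriction to the fibre. Then, with a sign independent of $\beta\in L_t^\times$,
\[
\alpha\big((\beta/\bar\beta)P\big)-\alpha(P)=\pm\cores_{L_t/F}(\chi,\beta).
\]
\end{lemma}

\begin{proof}
The map $\xi\mapsto(\xi/\bar\xi)P$ identifies the projective line of the $F$-vector space $L_t$ with the projective closure of the fibre. The points at infinity are given by $\xi\bar\xi=0$. The function $\phi=(\xi\bar\beta-\bar\xi\beta)/(\xi-\bar\xi)$ is defined over $F$, has divisor $[\beta]-[1]$, and takes the value $\beta$ at $\xi=0$. The formula is the reciprocity law for the residues of $\alpha\cup\phi$ on this projective line.
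\end{proof}

\begin{lemma}\label{lem:two}
Every $\alpha\in\Br X$ of $2$-power order lies in $\Br\QQ+\{0,\cA\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:vertical} it suffices to show that $\partial\alpha=0$. If not, replace $\alpha$ by a multiple so that $\partial\alpha$ has order $2$. Having trivial corestriction, $\partial\alpha$ is then the class in $L^\times/L^{\times2}$ of a squarefree polynomial $h\in\QQ[t]$. For points above the generic point of $\Aff^1$, Lemma~\ref{lem:translate} reads
\[
\alpha\big((\beta/\bar\beta)P\big)-\alpha(P)=(h,\Nm\beta).
\]
We take $P$ to be the generic point of $X$, and make three choices of $\beta$.

First let $\beta=z+\omega$, with $z$ a new variable. Both $P$ and $(\beta/\bar\beta)P$ define morphisms to $X$ from the open subset $z^2\ne fg$ of $X\times\Aff^1$, so $(h,z^2-fg)$ is unramified there. If an irreducible factor of $h$ did not divide $fg$, the residue along the corresponding fibre would be $z^2-fg$, which is not a square. Hence $h$ divides $fg$. As $fg$ is a square in $L$, we may assume that $h=c$ or $h=cf$ with $c\in\QQ^\times$.

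Next let $\beta=fx+y\omega$, for which $\Nm\beta=f$ and $\beta/\bar\beta=\varepsilon(P)$. Finally let $\beta=\omega$, for which $\Nm\beta=-fg$ and $\beta/\bar\beta=-1$. In both cases $P\mapsto(\beta/\bar\beta)P$ is a morphism $X\to X$. It follows that $(h,f)$ and $(h,-g)$ lie in $\Br X$.

If $h=c$, taking residues shows that $c$ is a square in both $E_f$ and $E_g$. Since $E_f\otimes E_g$ is a field, $c$ is a square in $\QQ$, contradicting $\partial\alpha\ne0$. If $h=cf$, then $(h,f)=(-c,f)$, and $(h,-g)=(c,-g)$ on $X$. So $-c$ is a square in $E_f$ and $c$ is a square in $E_g$. Then $-1$ is a square in $E_f\otimes E_g$, contradicting Lemma~\ref{lem:generic}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that $\sX_{f,g}$ has an adelic point $(P_v)$. We modify it so that it becomes orthogonal to $\Br X$.

Let $p$ and $\theta_1$ be as in Lemma~\ref{lem:generic}(2). If $t\in\ZZ_p$ and $f(t)g(t)$ is a unit, then the fibre above $t$ has a $\ZZ_p$-point. At such a point $t-\theta$ is a unit at every prime of $\QQ(\theta)$ above $p$, and $g(\theta)$ is a unit except at the prime given by $\theta_1$. So $\cA$ is trivial there exactly when $t-\theta_1$ is a square modulo $p$. Both cases occur, because $(p-1)/2>d_1+d_2$. By changing $P_p$, we may therefore assume that $\sum_v\inv_v\cA(P_v)=0$. After small perturbations, we may also assume that $fg$ vanishes at no $P_v$.

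For each prime $v$, let $\Gamma_v$ be the group of elements $r+s\omega$ of norm $1$ with $r,s\in\ZZ_v$, acting on the $\ZZ_v$-points of the fibre through $P_v$. It is a profinite Abelian group, so it is the product of its pro-$2$ part and a $2$-divisible group. By~\eqref{eq:eps}, we can move $P_v$ by an element of $\Gamma_v$ so that $\varepsilon(P_v)$ lies in the pro-$2$ part. This does not change $\cA(P_v)$, which depends only on $t$. By Lemma~\ref{lem:two}, the new adelic point is orthogonal to every class of $2$-power order.

Finally let $\alpha\in\Br X$ have odd order. The involution $\iota$ exchanges the two geometric points at infinity of the generic fibre, and $\cores_{L/K}\partial\alpha=0$. Hence $\partial(\alpha+\iota^*\alpha)=0$, and Lemma~\ref{lem:vertical} shows that the class $\alpha+\iota^*\alpha$, being of odd order, is constant. Subtracting half of it from $\alpha$, we may assume that $\iota^*\alpha=-\alpha$.

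Let $v$ be a prime. By Lemma~\ref{lem:translate} and Hilbert's Theorem~90, the map $\tau\mapsto\alpha(\tau P_v)-\alpha(P_v)$ is a homomorphism on $\Gamma_v$. It is killed by an odd integer, so it vanishes on the pro-$2$ part. Taking $\tau=\varepsilon(P_v)^{-1}$ gives
\[
\alpha(P_v)=\alpha(\iota P_v)=-\alpha(P_v),
\]
and so $\alpha(P_v)=0$. A class of odd order also vanishes at the real place. Since $\Br X$ is a torsion group, $(P_v)$ is orthogonal to all of it.
\end{proof}

It remains to deduce Corollary~\ref{cor}. We may ignore the pairs with $\deg f<d_1$ or $\deg g<d_2$. If $d_1+d_2$ is odd, every remaining pair is indefinite, and Theorem~\ref{thm}(1) applies. If $d_1$ and $d_2$ are both odd, then $f$ takes positive values, so $X(\RR)\ne\emptyset$ and every admissible pair has an adelic point. Such a pair is indefinite exactly when its two leading coefficients have the same sign. By Lemma~\ref{lem:density} this holds for half of the admissible pairs, and Theorems~\ref{thm} and~\ref{thm2} give the result.

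\begin{thebibliography}{99}

\bibitem{Bright} M.~Bright, \emph{Obstructions to the Hasse principle in families}, Manuscripta Math. 157 (2018); arXiv:1607.01303.

\bibitem{BBL} M.~Bright, T.~D. Browning and D.~Loughran, \emph{Failures of weak approximation in families}, Compos. Math. 152 (2016).

\bibitem{BLS} T.~Browning, P.~Le Boudec and W.~Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. 197 (2023).

\bibitem{BZ} T.~Browning and A.~Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem{CTSbook} J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{CTS26} J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, \emph{Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.

\bibitem{CTSSD} J.-L. Colliot-Th\'el\`ene, A.~N. Skorobogatov and P.~Swinnerton-Dyer, \emph{Hasse principle for pencils of curves of genus one whose Jacobians have rational $2$-division points}, Invent. Math. 134 (1998).

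\bibitem{CTX} J.-L. Colliot-Th\'el\`ene and F.~Xu, \emph{Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compos. Math. 145 (2009).

\bibitem{FS} C.~Frei and E.~Sofos, \emph{Random conic bundle surfaces satisfy the Hasse principle}, arXiv:2604.07047.

\bibitem{GS} A.~Ghosh and P.~Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. 229 (2022).

\bibitem{Harpaz1} Y.~Harpaz, \emph{Geometry and arithmetic of certain log K3 surfaces}, Ann. Inst. Fourier 67 (2017).

\bibitem{Harpaz2} Y.~Harpaz, \emph{Integral points on log K3 surfaces}, J. Eur. Math. Soc. 21 (2019).

\bibitem{HB} D.~R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).

\bibitem{JS} J.~Jahnel and D.~Schindler, \emph{On integral points on degree four del Pezzo surfaces}, Israel J. Math. 222 (2017).

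\bibitem{Nori} M.~V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) 16 (1983).

\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, third edition, Vieweg, 1997.

\bibitem{SS} A.~N. Skorobogatov and E.~Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. 231 (2023).

\end{thebibliography}

\end{document}
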